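\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\begin{center}
{\Large\bf Entanglement entropy and the quasiparticle formula\\[1ex]
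after an interaction quench in the Lieb--Liniger model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the growth of entanglement when a Bose--Einstein condensate evolves under the repulsive Lieb--Liniger Hamiltonian. The condensate has a slowly decaying exponential profile, and the coupling and the density are arbitrary. We prove that, on the ballistic scale, the von Neumann entropy of any finite union of bounded intervals obeys the quasiparticle formula conjectured by Alba, Bertini and Fagotti. On scales small compared with that of the profile, this yields the Alba--Calabrese formula. The proof rests on the coproduct property of Bethe vectors.
\end{abstract}

\section{Introduction}

Integrable models are among the few interacting quantum systems whose evolution far from equilibrium can be described quantitatively. A basic example is the Lieb--Liniger gas \cite{LL}, and a basic protocol is the quench, in which a simple pure state evolves with an interacting Hamiltonian. The total entropy stays zero. The entropy of a subsystem grows, and this growth of entanglement is what produces thermodynamic entropy in an isolated system.

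Calabrese and Cardy \cite{CC} attributed the growth to entangled pairs of quasiparticles emitted with opposite momenta. For models solved by the Bethe Ansatz, Alba and Calabrese \cite{AC1,AC2} turned this picture into a precise conjecture: an interval of length $\ell$ should have at time $t$ the entropy
\begin{equation}\label{AC}
S\simeq\int s(u)\,\min\big(\ell,\,2t|v^{\rm eff}(u)|\big)\,du .
\end{equation}
Here $s$ is the Yang--Yang entropy density of the stationary state and $v^{\rm eff}$ is the dressed velocity. For inhomogeneous states, Alba, Bertini and Fagotti \cite{ABF} conjectured a formula in which the pairs follow the curved characteristics of generalized hydrodynamics \cite{CDY,BCDF}.

What is known depends on the model. For the XY chain, which is a free fermion system, \eqref{AC} was derived in \cite{FC}. Inhomogeneous free systems were studied in \cite{BFPC}. For the Rule 54 cellular automaton the quasiparticle prediction was confirmed by exact calculations in \cite{KB}. For interacting Bethe Ansatz Hamiltonians there is numerical support, and a non-rigorous space-time duality argument gives the initial slope \cite{BKALC}. As far as we know, neither formula has been proved for such a Hamiltonian. For the quench from a condensate in the Lieb--Liniger model, the stationary state was found in \cite{KCC} at infinite coupling and in \cite{DWBC} at any coupling. Doyon and H\"ubner \cite{DH} proposed to derive the quasiparticle motion by stationary phase, and they point to the sum over permutations as an unresolved difficulty.

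In this paper we prove both formulas for the quench from a condensate, at every repulsive coupling and every density. We use the mechanism by which Liashyk, Pakuliak and Ragoucy \cite{LPR} compute scalar products, which goes back to the composite model of \cite{IK}. A Bethe vector of a composite system is a sum over partitions of its parameters, with a coefficient $\Omega$ that does not depend on the subsystems, and one arranges that a single partition survives. In \cite{LPR} the other partitions are removed by zeros of the vacuum eigenvalues. Here the subsystems are the two sides of the entanglement cut, and oscillations remove every partition that differs macroscopically from a distinguished one. The factor $\Omega$ then turns out to carry no extensive entanglement.

Two restrictions should be stated. We treat one family of initial profiles, the exponential ones on a half-line. The homogeneous formula \eqref{AC} is obtained by taking the ballistic limit first and then letting the profile become flat on the scale of $\ell$ and $t$. We do not prove that these two limits commute.

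Section \ref{s2} defines the quench and the quantities entering the conjectures. Section \ref{s3} contains the coproduct formula and the overlap of Bethe vectors with the condensate. In section \ref{s4} this overlap is compared with a Gaussian state of paired fermions. Section \ref{s5} analyses the sum over partitions, see proposition \ref{transfer}. The main results, theorem \ref{main} and corollary \ref{homog}, are in section \ref{s6}. Open questions are listed in section \ref{s7}, and an appendix contains the free fermion estimates.

\section{The Lieb--Liniger model and the quench\label{s2}}

\paragraph{The model.}
We consider $N$ bosons on the line with Hamiltonian
\[
H=-\sum_j\partial_{x_j}^2+2c\sum_{j<k}\delta(x_j-x_k),\qquad c>0 .
\]
Wave functions are viewed as elements of $L^2(\{x_1<\dots<x_N\})$. The bosonic Fock space of a set $I\subset\RR$ is denoted $\cB(I)$.

\paragraph{The quench.}
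Fix $n>0$. Let $N$ be even and put
\begin{equation}\label{quench}
\eta=\frac n{2N},\qquad
\psi_0=\sqrt{N!}\,\prod_{j=1}^N\sqrt{2\eta}\,e^{-\eta x_j}\one_{x_j>0},\qquad
\psi_t=e^{-iNtH}\psi_0\quad(t\ge0).
\end{equation}
The initial density at the point $Nx$, $x>0$, is $n(x)=ne^{-nx}$. Let $a_1<\dots<a_{2m}$ and $A=[a_1,a_2)\cup\dots\cup[a_{2m-1},a_{2m})$. If $p_1\ge p_2\ge\dots$ are the eigenvalues of the reduced density matrix of $\psi_t$ on $\cB(NA)$, the entanglement entropy is
\[
S_N(A,t)=-\sum_kp_k\log p_k .
\]

\paragraph{Notations.}
A bar denotes a tuple, and $\bar u_j$ is $\bar u$ with $u_j$ removed. Constants $C$ do not depend on $N$, and all estimates are for large $N$. We write $\cF(\mathfrak k)$ for the fermionic Fock space over $\mathfrak k$. An antisymmetric function of $M$ variables has squared norm $\frac1{M!}\int|f|^2$, and $\Gamma(V)=\bigoplus_M V^{\otimes M}$. We set $\mathfrak h=L^2(\RR,du/2\pi)$ and
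\[
\gamma(u)=\frac{c+iu}{\sqrt{c^2+u^2}},\qquad \varphi(u)=\frac{2c}{c^2+u^2},\qquad
\mathsf Tg=\frac{\varphi*g}{2\pi},
\]
\[
\sigma(p)=-p\log p-(1-p)\log(1-p).
\]

A vector $\Psi$ of a bipartite Hilbert space has Schmidt coefficients $\mathsf s_k$, whose squares are its Schmidt weights. We put $\|\Psi\|_1=\sum_k\mathsf s_k$ and $\|\Psi\|_\infty=\max_k\mathsf s_k$. For an operator between bipartite spaces, let
\[
\|O\|_\pi=\inf\Big\{\sum_i\|O_i'\|\,\|O_i''\|\ :\ O=\sum_iO_i'\otimes O_i''\Big\}.
\]
This norm is submultiplicative. The operator $O$ increases each of $\|\Psi\|_1$, $\|\Psi\|$, $\|\Psi\|_\infty$ by a factor at most $\|O\|_\pi$.

\paragraph{Bethe vectors.}
For $M$ particles the Bethe vectors are
\begin{equation}\label{BV}
\BB(\bar u|\bar x)=\sum_{P\in\mathfrak S_M}\sgn P\,\prod_{j<k}\gamma(u_{Pk}-u_{Pj})\ e^{i\sum_ju_{Pj}x_j}.
\end{equation}
We use their orthogonality and completeness \cite{Gaudin,HO} (see also \cite{PS}) in the following form. The map
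\begin{equation}\label{U}
(Uf)(\bar x)=\frac1{M!}\int f(\bar u)\,\BB(\bar u|\bar x)\frac{d\bar u}{(2\pi)^M}
=\int f(\bar u)\prod_{j<k}\gamma(u_k-u_j)\,e^{i\bar u\cdot\bar x}\frac{d\bar u}{(2\pi)^M}
\end{equation}
is unitary from $\cF(\mathfrak h)$ onto $\cB(\RR)$, and $U^*HU$ is multiplication by $\sum_ju_j^2$.

\paragraph{Quasiparticles.}
The pseudo-energy associated in \cite{DWBC} with a condensate of density $n$ solves
\begin{equation}\label{TBA}
\varepsilon_n(u)=\log\frac{u^2(u^2+c^2/4)}{n^2c^2}-\mathsf T\log(1+e^{-\varepsilon_n})(u),\qquad \log(1+e^{-\varepsilon_n})\in L^1 .
\end{equation}
Existence and uniqueness are recovered in proposition \ref{saddle}, whose proof does not use the rest of this paragraph. The occupation $\vartheta_n=(1+e^{\varepsilon_n})^{-1}$ is even, is smaller than $1$ for $u\ne0$, and is $O(u^{-4})$. Hence $q=\sup\mathsf T\vartheta_n<1$. For $g=1$ and $g=2u$, the equation $g^{\rm dr}=g+\mathsf T(\vartheta_ng^{\rm dr})$ therefore has a unique solution with $g^{\rm dr}-g$ bounded. The entropy density and the dressed velocity are
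\[
s_n=\frac{1^{\rm dr}}{2\pi}\,\sigma(\vartheta_n),\qquad v_n^{\rm eff}=\frac{(2u)^{\rm dr}}{1^{\rm dr}} .
\]

We describe the characteristics of generalized hydrodynamics by the free coordinate of \cite{DSY}, using the fixed point equation of \cite{HD}:
\begin{equation}\label{Y}
Y_t(x,u)=x-2ut+\int\frac{dv}{2\pi}\,\varphi(u-v)\int_{-\infty}^{Y_t(x,v)}\vartheta(y,v)\,dy,
\qquad
\vartheta(y,u)=\frac{\one_{y>0}}{1+e^{\varepsilon_n(u)+2ny}} .
\end{equation}

\begin{lemma}\label{char}
Equation \eqref{Y} has a unique solution with $Y_t+2ut$ bounded in $u$. It is continuous in $u$, and increasing and bi-Lipschitz in $x$. The function $Y_0(x,u)$ is even in $u$ and vanishes at $x=0$. For $x>0$ one has $\vartheta(Y_0(x,u),u)=\vartheta_{n(x)}(u)$ and, uniformly in $u$,
\begin{equation}\label{dY}
\lim_{\lambda\to0}\frac{Y_{\lambda t}(x+\lambda a,u)-Y_0(x,u)}\lambda=1^{\rm dr}(u)\big(a-t\,v^{\rm eff}_{n(x)}(u)\big),
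\end{equation}
where the dressing is taken at density $n(x)$.
\end{lemma}

\begin{proof}
As an equation for $Y_t+2ut$, \eqref{Y} is a contraction of ratio $q$ in the supremum norm. The difference $D=Y_{t'}(x',\cdot)-Y_t(x,\cdot)$ solves
\begin{equation}\label{diff}
D=x'-x-2u(t'-t)+\mathsf T(\tilde\vartheta D),
\end{equation}
where $\tilde\vartheta(u)\in[0,\vartheta_n(u)]$ is the mean of $\vartheta(\cdot,u)$ between the two values of $Y$. For $t'=t$ and $x'>x$ this gives $x'-x\le D\le(x'-x)/(1-q)$.

Uniqueness gives $Y_0(0,u)=0$. For $x>0$, doing the integral over $y$ in \eqref{Y} shows that $\varepsilon_n+2nY_0(x,\cdot)$ solves \eqref{TBA} at density $n(x)$. So it equals $\varepsilon_{n(x)}$.

By \eqref{diff}, the quotient in \eqref{dY} differs from $-2ut$ by a uniformly bounded function. Thus $\tilde\vartheta\to\vartheta_{n(x)}$ pointwise, and \eqref{dY} follows from \eqref{diff}, dominated convergence and $q<1$.
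\end{proof}

The position $X_t(x,u)$ of the quasiparticle of rapidity $u$ emitted at $x$ is defined by
\begin{equation}\label{X}
Y_t\big(X_t(x,u),u\big)=Y_0(x,u).
\end{equation}

\section{Properties of Bethe vectors\label{s3}}

\subsection{Coproduct property}

The points $Na_i$ cut the line into intervals $I_0,\dots,I_{2m}$. We call $i$ the color of $I_i$, so that $NA$ consists of the intervals of odd color. Let $\bar x^{(i)}$ be the part of $\bar x$ in $I_i$. Grouping the terms of \eqref{BV} gives the coproduct formula \cite{IK,LPR}
\[
\BB(\bar u|\bar x)=\sum_{\rm part}\pm\,\Omega\,\prod_i\BB(\bar u^{(i)}|\bar x^{(i)}),\qquad
\Omega=\prod_{i<i'}\ \prod_{u\in\bar u^{(i)}}\ \prod_{u'\in\bar u^{(i')}}\gamma(u'-u).
\]
The sum is over partitions of $\bar u$ with $|\bar u^{(i)}|=|\bar x^{(i)}|$, and $\pm$ is the sign of the shuffle. We need the operator form, which is read off from the last expression in \eqref{U}:
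\begin{equation}\label{cop}
U=(U_0\otimes\dots\otimes U_{2m})\,\Omega\,\Delta,\qquad
(\Delta f)(\bar u^{(0)};\dots;\bar u^{(2m)})=f(\bar u^{(0)},\dots,\bar u^{(2m)}).
\end{equation}
Here $U_i:\cF(\mathfrak h)\to\cB(I_i)$ is $U$ followed by restriction, so $\|U_i\|\le1$. The map $\Delta$ colors the fermions in all possible ways. It is defined over any one-particle space and intertwines $\Gamma(V)$ with $\Gamma(V)^{\otimes(2m+1)}$.

\subsection{Recurrence relation for the overlap}

Keep $\eta=n/2N$ and put $z_j=\eta+iu_j$. For any $M$, let $f_M$ be the image under $U^*$ of $\prod_{j\le M}e^{-\eta x_j}\one_{x_j>0}$, so that
\begin{equation}\label{normf}
\|f_M\|^2=(2\eta)^{-M}/M!\,.
\end{equation}
On a segment $[0,\ell]$ this overlap would be a sum over partitions, weighted by factors $e^{-\ell z_j}$. On the half-line these factors vanish, and only the analogue of the highest coefficient of \cite{LPR} remains. Its product form is known from the KPZ equation with half-flat data \cite{LDC,OQR}. We include a proof because identity \eqref{pf} is needed afterwards.

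\begin{prop}\label{overlap}
One has
\begin{equation}\label{fM}
f_M=J\,\prod_j\frac1{z_j}\prod_{j<k}\frac{z_j-z_k}{z_j+z_k},\qquad
J=\prod_{j<k}\frac{c+z_j+z_k}{\sqrt{c^2+(u_j-u_k)^2}} .
\end{equation}
\end{prop}

\begin{proof}
Put
\[
\cR(\lambda)=\prod_k\frac{(\lambda+z_k)(\lambda+c-z_k)}{(\lambda-z_k)(\lambda+c+z_k)},\qquad
\Pi_j=\prod_{k\ne j}\frac{(z_j+z_k)(c+z_j-z_k)}{(z_j-z_k)(c+z_j+z_k)} .
\]
The function $\cR$ is rational in $\lambda(\lambda+c)$. Its partial fraction expansion in that variable is
\begin{equation}\label{pf}
\cR(\lambda)=1+\sum_j\frac{2c\,z_j\Pi_j}{(\lambda-z_j)(\lambda+c+z_j)} .
\end{equation}
The behaviour at $\lambda=\infty$ gives $\sum_jz_j\Pi_j=\sum_jz_j$.

Integrating the complex conjugate of \eqref{BV}, we find that $Z=f_M\prod_{j<k}\sqrt{c^2+(u_j-u_k)^2}$ equals
\[
Z(\bar z)=\sum_P\sgn P\,\prod_{j<k}(c+z_{Pj}-z_{Pk})\prod_j\frac1{z_{Pj}+\dots+z_{PM}} .
\]
Sorting the terms by the value of $P1$ gives the recurrence
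\[
Z(\bar z)\sum_jz_j=\sum_j(-1)^{j-1}Z(\bar z_j)\prod_{k\ne j}(c+z_j-z_k).
\]
For the expression \eqref{fM}, the $j$-th term on the right is $z_j\Pi_jZ(\bar z)$. So this expression solves the recurrence, and it is correct for $M=0$.
\end{proof}

\subsection{Bounds on the charges}

Let $f=f_N/\|f_N\|=U^*\psi_0$. We write $\PP$ and $\EE$ for the distribution of rapidities with density $|f|^2$. Define
\[
Q(r)=\sum_j\sin ru_j,\qquad \cQ=\int_0^\infty\frac{e^{-cr}(1+e^{-2\eta r})}{r}\,Q(r)^2\,dr .
\]
Homogeneous integrable initial states are annihilated by the odd charges \cite{PPV}. The next lemma is a quantitative substitute for this property.

\begin{lemma}\label{odd}
$\EE\,\cQ\le CN^{3/4}$.
\end{lemma}

\begin{proof}
Let $\lambda=\kappa+i\tau$ with $\kappa\ge c/4$. By \eqref{fM}, $|z_j\Pi_jf_N(\bar u)|=|f_{N-1}(\bar u_j)|$. The function
\[
\frac{2c}{(\lambda-z)(\lambda+c+z)}=\frac{2c}{2\lambda+c}\Big(\frac1{\lambda-z}+\frac1{\lambda+c+z}\Big),\qquad z=\eta+iu,
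\]
has squared norm at most $C/(\kappa|\lambda|^2)$ in $\mathfrak h$. Since $\|f_{N-1}\|^2=n\|f_N\|^2$, identity \eqref{pf} and the Cauchy--Schwarz inequality give
\[
\EE|\cR(\lambda)-1|^2\le \frac{CN}{\kappa|\lambda|^2}.
\]
Using $(\log_+|\cR|)^2\le C|\cR-1|^{3/2}$, we get
\begin{equation}\label{logplus}
\EE\int(\log_+|\cR|)^2d\tau\le CN^{3/4}\kappa^{-5/4}.
\end{equation}

By Frullani's integral,
\[
\log\cR(\lambda)=2\int_0^\infty e^{-\lambda r}\,\frac{1-e^{-cr}}r\sum_j\sinh(rz_j)\,dr .
\]
Let $L(\lambda)$ be the same integral with $\sum_j\sinh(rz_j)$ replaced by $iQ(r)$. These two functions of $r$ differ by at most $N\eta re^{\eta r}$, so Plancherel's theorem gives $\int|\log\cR-L|^2d\tau\le C\kappa^{-3}$. The reflection $\bar u\to-\bar u$ preserves $\PP$ and changes the sign of $L$. Therefore, by Plancherel's theorem again and \eqref{logplus},
\begin{align*}
4\pi\,\EE\int_0^\infty e^{-2\kappa r}\Big(\frac{1-e^{-cr}}r\Big)^2Q(r)^2dr
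&=\EE\int(\operatorname{Re}L)^2d\tau
=2\,\EE\int(\operatorname{Re}L)_+^2d\tau\\
&\le CN^{3/4}\kappa^{-5/4}.
\end{align*}
Integration over $\kappa\ge c/4$ proves the lemma.
\end{proof}

The sharp edge of $\psi_0$ makes its mean energy infinite. The following bound is enough.

\begin{lemma}\label{energy}
For $E\ge1$, $\ \PP\big(\sum_ju_j^2>EN\big)\le CE^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\psi'=\psi_0\prod_j\min(1,E^{1/2}x_j)$. Then $\|\psi_0-\psi'\|^2\le nE^{-1/2}$. The kinetic energy of $\psi'$ is at most $CE^{1/2}$, and its interaction energy is at most $CN$. Apply Markov's inequality to $\psi'$.
\end{proof}

\section{Reduction to a paired Gaussian state\label{s4}}

For even $M$, the product multiplying $J$ in \eqref{fM} is a Pfaffian by Schur's identity. This reflects the Gaussian nature of the state at $c=\infty$ \cite{KCC}. We show here that at finite $c$ the modulus of $J$ can be replaced by a one-body weight, up to a factor $e^{o(N)}$ on typical configurations.

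\subsection{Paired states and wave packets}

Let $\cK$ be the real Hilbert space $L^2(\RR_+,2ne^{-cr}dr)$. For $h\in\cK$ put
\[
\hat h(u)=\langle h,\cos(u\,\cdot)\rangle_\cK,\qquad b_h(u)=(1+4u^2/c^2)^{-1/4}e^{\hat h(u)/2}.
\]
The function $b_h$ is even and bounded, and $\log b_h$ is holomorphic with bounded derivative for $|\operatorname{Im}u|\le c/4$. Let $\tilde G_h\in\cF(\mathfrak h)$ have the components
\[
n^{M/2}\prod_jb_h(u_j)\ \Pf\Big[\frac{z_j-z_k}{z_jz_k(z_j+z_k)}\Big]=n^{M/2}\,\frac{f_M}J\,\prod_jb_h(u_j)\qquad(M\text{ even}),
\]
and no odd components. Let $G_h=\tilde G_h/\|\tilde G_h\|$, and put
\[
\varepsilon^h(u)=\log\frac{u^2(u^2+c^2/4)}{n^2c^2}-2\hat h(u),\qquad
\vartheta^h(y,u)=\frac{\one_{y>0}}{1+e^{\varepsilon^h(u)+2ny}} .
\]

We analyse these states in a tight frame of wave packets, as in \cite{DGM}. Let $w=N^{-3/4}$, and choose a real even $\chi\in C_c^\infty(-1,1)$ with $\sum_{k\in\ZZ}\chi(\cdot-k)^2=1$. Define
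\[
e_\xi(u)=\sqrt{\pi/w}\ \chi\Big(\frac{u-v}w\Big)e^{-iNyu},\qquad
\xi=(y,v)\in\Lambda=\frac\pi{Nw}\ZZ\times w\ZZ ,
\]
and $(Vg)(\xi)=\langle e_\xi,g\rangle$. Fourier series identify $\ell^2(\Lambda)$ with $\bigoplus_vL^2\big((v-w,v+w),du/2\pi\big)$. Then $Vg=(\chi_vg)_v$, where $\chi_v=\chi((\cdot-v)/w)$. So $V$ is an isometry, functions of $u$ act on $\ell^2(\Lambda)$, and $V^*$ intertwines this action with the one on $\mathfrak h$.

The unit vector $F_h=\Gamma(V)G_h$ defines a random finite subset $\{\xi_j\}$ of $\Lambda$. We use the weight $W(\xi)=\lceil\log(2+|\xi|)\rceil$. For $B\subset\RR^2$, the set $\check B$ is the image of $B$ under $(y,u)\mapsto(y,-u)$.

\begin{lemma}\label{gauss}
Fix $h\in\cK$ and $\delta>0$.
\begin{enumerate}
\item[(i)] The mean particle number of $G_h$ is $O(N)$, and
\[
\frac1N\log\|\tilde G_h\|^2\to\cP(h)=\frac1{4\pi}\int_0^\infty dy\int du\,\log\big(1+e^{-\varepsilon^h(u)-2ny}\big).
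\]
\item[(ii)] Let $g:\RR^2\to\RR$ be continuous almost everywhere, with $|g|\le W$. In the state $F_h$, the probability that $\frac1N\sum_jg(\xi_j)$ differs from $\int g\,\vartheta^h\frac{dy\,du}{2\pi}$ by more than $\delta$ is exponentially small in $N$.
\item[(iii)] Let $B\subset\RR^2$ have a boundary of measure zero, and put $\Sigma=\int_{B\setminus\check B}\sigma(\vartheta^h)\frac{dy\,du}{2\pi}$. For the bipartition $\Lambda\cap B$, $\Lambda\setminus B$, the Schmidt weights $p$ of $F_h$ with $|\frac1N\log p+\Sigma|>\delta$ have an exponentially small sum.
\end{enumerate}
\end{lemma}

This lemma concerns free fermions only. It is proved in appendix \ref{app}.

\subsection{Determination of the one-body weight}

Put $\Xi(r)=\frac1N\sum_j\cos ru_j$, viewed as an element of $\cK$.

\begin{prop}\label{saddle}
Equation \eqref{TBA} has a unique solution, and there is $h_*\in\cK$ with $\varepsilon^{h_*}=\varepsilon_n$ such that $\Xi\to h_*$ in $\PP$-probability. On the $N$-particle sector $f=\cJ\,G_{h_*}$, where $\cJ$ is a constant multiple of $J/\prod_jb_{h_*}(u_j)$ and, uniformly in $\bar u$,
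\begin{equation}\label{cJ}
\log|\cJ|^2=\frac N2\|\Xi-h_*\|^2+\cQ+o(N).
\end{equation}
\end{prop}

\begin{proof}
Applying Frullani's integral to each factor of $J$ gives the exact formula
\begin{equation}\label{logJ}
\log|J|^2=N^2\int_0^\infty e^{-cr}\,\frac{1-e^{-2\eta r}}r\,\Xi(r)^2dr+\cQ-\frac12\sum_j\log\frac{(c+2\eta)^2+4u_j^2}{c^2}.
\end{equation}
For $M\le CN$ the first term is $\frac N2\|\Xi\|^2+O(1)$. Also $\sum_j\hat h(u_j)=N\langle h,\Xi\rangle$. Put $\cA(h)=\cP(h)-\frac12\|h\|^2$. For fixed $h$ and even $M\le CN$, lemma \ref{gauss}(i) then gives
\begin{equation}\label{ratio}
n^M|f_M|^2=|G_h|^2\exp\Big(N\cA(h)+\frac N2\|\Xi-h\|^2+\cQ+o(N)\Big),
\end{equation}
uniformly in $M$ and $\bar u$. Choose $C$ so that $M\le CN$ has probability at least $\frac12$ in the state $G_h$. By \eqref{normf}, $n^M\|f_M\|^2=N^M/M!$. Summing and integrating \eqref{ratio} gives $e^N\ge\frac12e^{N\cA(h)+o(N)}$. Hence $\cA\le1$ on $\cK$.

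Suppose that $\cA(h)=1$. Then $h$ is a critical point of $\cA$, which means
\begin{equation}\label{crit}
h(r)=\frac1{4\pi n}\int\cos(ru)\,\log\big(1+e^{-\varepsilon^h(u)}\big)\,du .
\end{equation}
It follows that $2\hat h=\mathsf T\log(1+e^{-\varepsilon^h})$, so $\varepsilon^h$ solves \eqref{TBA}. If $\varepsilon$ and $\varepsilon'$ both solve \eqref{TBA}, the function $d=|\log(1+e^{-\varepsilon})-\log(1+e^{-\varepsilon'})|$ satisfies
\[
d\le|\varepsilon-\varepsilon'|\le\mathsf Td .
\]
The first inequality is strict wherever $\varepsilon\ne\varepsilon'$, while $\int\mathsf Td=\int d$. So $\varepsilon=\varepsilon'$. By \eqref{crit}, at most one $h$ satisfies $\cA(h)=1$.

Now take $M=N$ in \eqref{ratio}. By Stirling's formula,
\begin{equation}\label{ratio2}
|f|^2=|G_h|^2\exp\Big(N(\cA(h)-1)+\frac N2\|\Xi-h\|^2+\cQ+o(N)\Big).
\end{equation}
By lemma \ref{odd}, $\cQ\le N^{7/8}$ with probability tending to one. Thus, if $\cA(h)<1$, the event $\|\Xi-h\|^2<1-\cA(h)$ has probability tending to zero. By a finite covering, $\PP(\Xi\in\mathcal C)\to0$ for every compact set $\mathcal C$ on which $\cA<1$.

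On the event $\sum_ju_j^2\le EN$, the vector $\Xi$ lies in a fixed compact subset of $\cK$, namely the continuous image of the probability measures with second moment at most $E$. So lemma \ref{energy} shows that the laws of $\Xi$ are tight. Hence a point $h_*$ with $\cA(h_*)=1$ exists, and $\Xi\to h_*$ in probability. Formula \eqref{cJ} is \eqref{ratio2} at $h=h_*$.
\end{proof}

\section{Sum formula for the evolved state\label{s5}}

We now combine proposition \ref{saddle} with the coproduct formula. Write $F=F_{h_*}$ and $\mu=\vartheta\,dy\,du/2\pi$, and note that $\vartheta^{h_*}=\vartheta$. The $N$-particle component of $F$ is an antisymmetric function of $\bar\xi\in\Lambda^N$, $\xi_j=(y_j,v_j)$, of modulus at most $1$.

\subsection{Expansion in wave packets}

The \emph{pattern} of a family of points of $\Lambda$ is the multiset of their rapidities $v_j$. There are only $e^{o(N)}$ patterns with at most $N$ elements and $\sum_jv_j^2\le N^{9/8}$. Indeed, $O(N^{7/8})$ values of $v$ satisfy $|v|\le N^{1/8}$, and at most $N^{7/8}$ elements lie outside this range, each with at most $N^2$ possible values.

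\begin{lemma}\label{typ}
There are permutation invariant sets $\cE\subset\Lambda^N$ with the following properties.
\begin{enumerate}
\item[(a)] $\|f-\cJ\,\Gamma(V^*)\one_\cE F\|\to0$.
\item[(b)] Uniformly for $\bar\xi\in\cE$, one has $\sum_jv_j^2\le N^{9/8}$, $\cQ(\bar v)\le N^{7/8}$, and $|\cJ|\le e^{o(N)}$ on the box $\max_j|u_j-v_j|\le w$.
\item[(c)] Along any sequence $\bar\xi\in\cE$, the measures $\frac1N\sum_j\delta_{\xi_j}$ converge weakly to $\mu$, and $W$ is uniformly integrable for them.
\item[(d)] $\|\one_\cE\|_\pi\le e^{o(N)}$ for any bipartition of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\delta_N\to0$ with $\delta_N\ge N^{-1/2}$ and $\PP(\|\Xi-h_*\|>\delta_N/2)\to0$. Define $\cE'\subset\Lambda^N$ by the first two conditions of (b) and $\|\Xi(\bar v)-h_*\|\le\delta_N$. Moving every rapidity by at most $w$ changes $\Xi$ by $O(w)$ and $\sqrt\cQ$ by $O(Nw)$. So \eqref{cJ} shows that the supremum $\cJ_N$ of $|\cJ|$ over the boxes of $\cE'$ is $e^{o(N)}$.

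Membership in $\cE'$ depends only on $\bar v$. Therefore $\Gamma(V^*)\one_{\cE'}\Gamma(V)$ is multiplication by $\sum_{\bar v}\prod_j\chi_{v_j}(u_j)^2$, the sum being over the allowed $\bar v$. This function takes values in $[0,1]$. By lemmas \ref{odd} and \ref{energy} and the choice of $\delta_N$, it equals $1$ with $\PP$-probability tending to one. This proves (a) for $\cE'$.

Let $g_1=W,g_2,g_3,\dots$ enumerate $W$, the functions $W\one_{|\xi|>R}$ with $R\in\mathbb N$, and the indicators of bounded rational rectangles. Define $\cE_k\subset\Lambda^N$ by
\[
\Big|\frac1N\sum_jg_i(\xi_j)-\int g_i\,d\mu\Big|\le\frac1k\qquad(i\le k).
\]
For fixed $k$, lemma \ref{gauss}(ii) gives $\cJ_N\|\one_{\cE'\setminus\cE_k}F\|\to0$. This remains true for some sequence $k_N\to\infty$ with $k_N\le\log N$. The set $\cE=\cE'\cap\cE_{k_N}$ satisfies (a), (b) and (c).

Finally, membership in $\cE$ is determined by the patterns on the two sides of the bipartition and by $2k_N$ integers in $[0,CN]$. So $\one_\cE$ is a sum of $e^{o(N)}$ product projections.
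\end{proof}

By (a) and the unitarity of $U$, we have in $L^2$
\begin{equation}\label{sum}
\psi_t(\bar x)=\sum_{\bar\xi\in\cE}F(\bar\xi)\,\mathcal I(\bar\xi|\bar x)+o(1),
\end{equation}
where
\[
\mathcal I(\bar\xi|\bar x)=\int\cJ(\bar u)\prod_{j<k}\gamma(u_k-u_j)\prod_je_{\xi_j}(u_j)\,e^{iu_jx_j-iNtu_j^2}\,\frac{du_j}{2\pi}.
\]
Only tuples of distinct points contribute to \eqref{sum}. The stationary points of $\mathcal I$ are governed by the quantities
\[
d_j=\frac{x_j}N-y_j-2tv_j+\frac1{2N}\sum_k\Big(\sgn(j-k)\,\varphi(v_j-v_k)+\varphi(v_j+v_k)\Big).
\]
The equations $d_j=0$ are those of \cite{DH}, with an additional last term that comes from the phase of $J$.

\begin{lemma}\label{phase}
For every integer $l\ge1$ there is $C_l$ such that, for all $\bar\xi\in\cE$ and all $\bar x$,
\[
|\mathcal I(\bar\xi|\bar x)|\le C_l^N\prod_j\big(1+Nw|d_j|\big)^{-l}.
\]
\end{lemma}

\begin{proof}
Substitute $u_j=v_j+w\zeta_j$. Apart from the cutoffs $\chi(\zeta_j)$, the integrand is a constant times $e^{\Phi(\bar u)}$, with $\Phi$ holomorphic on the polydisc $|\zeta_j|\le2$. There $\sum_{j,k}|\partial_j\partial_k\Phi|\le CN^2$. Direct differentiation gives $\operatorname{Im}\partial_j\Phi(\bar v)=Nd_j+O(1)$. From \eqref{logJ} and the Cauchy--Schwarz inequality,
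\[
|\operatorname{Re}\partial_j\Phi(\bar v)|\le C+C\sqrt{\cQ(\bar v)}\le C\sqrt N .
\]
Hence
\[
|\mathcal I|=\Big(\frac w{4\pi}\Big)^{N/2}|\cJ(\bar v)|\ \Big|\int e^{\rho(\bar\zeta)}\prod_j\chi(\zeta_j)\,e^{iNwd_j\zeta_j}\,d\zeta_j\Big|,
\]
where $\rho$ is holomorphic on the polydisc and $|\rho|\le C(wN^{3/2}+w^2N^2)\le CN$. By Cauchy's estimates, every derivative of $e^\rho\prod_j\chi(\zeta_j)$ of order at most $l$ in each variable is bounded by $C_l^N$. Integrate by parts $l$ times in each variable for which $Nw|d_j|>1$.
\end{proof}

\subsection{Selection of the partitions}

In a term of \eqref{sum}, give $\xi_j$ the color of the interval containing $x_j$. This is the partition that appears in the coproduct formula. We compare it with a fixed partition of phase space: the \emph{natural color} of $(y,v)$ is the number of indices $i$ with $Y_t(a_i,v)\le y$. Let $D$ be the set of points $\xi_j$ whose color is not the natural one, and let $W(D)=\sum_{\xi\in D}W(\xi)$.

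The cells of $\Lambda$ have area $\pi/N$. So for $\theta\ge3$, the number of colored sets $D\subset\Lambda$ with $W(D)\le\delta N$ is at most
\begin{equation}\label{count}
e^{\theta\delta N}\prod_{\xi\in\Lambda}\big(1+(2m+1)e^{-\theta W(\xi)}\big)\le\exp\big(\theta\delta N+C2^{-\theta}N\big).
\end{equation}

\begin{prop}\label{select}
For every $\delta>0$, the sum of the terms of \eqref{sum} with $W(D)>\delta N$ tends to zero in $L^2$.
\end{prop}

\begin{proof}
We first show that there is $\kappa>0$ such that, for large $N$, each of these terms has $|d_j|>\kappa$ for at least $\kappa N$ indices. If not, there is a sequence of terms with $N\to\infty$, $W(D)>\delta N$, and $d_j=o(1)$ uniformly outside a set of $o(N)$ indices. Since $\mu$ is even in $u$, lemma \ref{typ}(c) gives, uniformly in $j$,
\begin{equation}\label{dj}
d_j=\frac{x_j}N-y_j-2tv_j+\frac1N\sum_{k<j}\varphi(v_j-v_k)+o(1).
\end{equation}
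Fix an endpoint $a=a_i$. Along a subsequence, $\frac1N\sum_{x_j<Na}\delta_{\xi_j}$ converges weakly to a measure $\mu^-\le\mu$. Put
\[
Y(u)=a-2ut+\int\varphi(u-v)\,\mu^-(dy\,dv).
\]
The $x_j$ are increasing and $\varphi>0$. So, outside the exceptional indices, \eqref{dj} gives $y_j\le Y(v_j)+o(1)$ when $x_j<Na$, and $y_j\ge Y(v_j)-o(1)$ otherwise. Thus $\mu^-$ is carried by $\{y\le Y(u)\}$ and $\mu-\mu^-$ by $\{y\ge Y(u)\}$. The graph of $Y$ is $\mu$-null, so $\mu^-=\one_{y<Y(u)}\,\mu$. Hence $Y$ solves \eqref{Y}, and $Y=Y_t(a,\cdot)$ by lemma \ref{char}.

It follows that the conditions $x_j<Na$ and $y_j<Y_t(a,v_j)$ agree for all but $o(N)$ indices. Doing this for each endpoint gives $|D|=o(N)$. Uniform integrability then gives $W(D)=o(N)$, a contradiction.

By lemma \ref{phase}, the terms in question are therefore bounded by
\[
C_l^N(\kappa N^{1/4})^{-(l-1)\kappa N}\prod_j(1+Nw|d_j|)^{-1}.
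\]
For fixed $\bar\xi$, the last product has norm at most $(2/w)^{N/2}$ in $L^2(d\bar x)$. Since $\sum_jW(\xi_j)\le CN$ on $\cE$, the bound \eqref{count} shows that $\cE$ contains at most $N!\,e^{CN}$ tuples of distinct points. The total norm is thus at most
\[
C_l^N\,N^{2N}(\kappa N^{1/4})^{-(l-1)\kappa N},
\]
after enlarging $C_l$. This tends to zero if $(l-1)\kappa>8$.
\end{proof}

The sum over permutations was bounded here simply by its number of terms. This is possible because a macroscopic deviation involves of the order of $N$ particles, and each of them contributes an arbitrary negative power of $N$.

\subsection{The remaining partitions}

Let $B\subset\RR^2$ be the set of points of odd natural color:
\begin{equation}\label{B}
B=\{(Y_t(x,u),u)\ :\ x\in A,\ u\in\RR\}.
\end{equation}
Its boundary lies in finitely many continuous graphs, so it has measure zero.

\begin{prop}\label{transfer}
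For every $\beta>0$ there are operators
\[
O_N:\ \cF\big(\ell^2(\Lambda\cap B)\big)\otimes\cF\big(\ell^2(\Lambda\setminus B)\big)\to\cB(NA)\otimes\cB(\RR\setminus NA)
\]
such that $\|O_N\|_\pi\le e^{\beta N}$ for large $N$ and $\|\psi_t-O_NF\|\to0$.
\end{prop}

\begin{proof}
Let $\Delta_\delta$ be $\Delta$, taken over $\ell^2(\Lambda)$, followed by the projection on the colorings with $W(D)\le\delta N$. Put
\[
O_N=(R_0\otimes\dots\otimes R_{2m})\ \Omega\,\cJ\ \Delta_\delta\ \one_\cE,\qquad R_i=U_i\,e^{-iNt\sum u_j^2}\,\Gamma(V^*).
\]
By \eqref{cop}, $O_NF$ is the sum of the terms of \eqref{sum} with $W(D)\le\delta N$. So $\|\psi_t-O_NF\|\to0$ by proposition \ref{select}. We now bound the factors of $O_N$, splitting the intermediate spaces into odd and even colors. The first factor is a tensor product of contractions, and the last one is covered by lemma \ref{typ}(d).

\emph{The factor $\Delta_\delta$.} It is a sum over the colored sets $D$. The term of a given $D$ annihilates the fermions of $D$, gives every other fermion its natural color, and creates the fermions of $D$ again with their prescribed colors. Up to signs that depend only on the parities of the particle numbers of each color, this is a tensor product of two contractions. So each term has $\|\cdot\|_\pi\le C$. By \eqref{count} with $\theta=\delta^{-1/2}$, we get $\|\Delta_\delta\|_\pi\le e^{\beta N/2}$ for $\delta$ small enough.

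\emph{The factor $\Omega\cJ$.} It preserves the pattern of each color, and only $e^{o(N)}$ collections of patterns occur in the range of $\Delta_\delta\one_\cE$. Fix one of them. The part of $\log(\Omega\cJ)$ that couples odd and even colors is a sum of at most $N^2$ terms $\omega(u_j,u_k)$. Each $\omega$ is a linear combination, with bounded coefficients, of
\[
\log\big(c\pm i(u_j-u_k)\big)\qquad\text{and}\qquad\log\big(c+2\eta+i(u_j+u_k)\big).
\]
Expand $\omega$ at $(v_j,v_k)$. The coefficient of $(u_j-v_j)^p(u_k-v_k)^{p'}$ is at most $C^{p+p'}$ when $p+p'\ge1$, and it depends only on $v_j$, $v_k$ and the two colors. The terms with $p=0$ or $p'=0$ act on one side only. In the other terms, sum first over the particles with given color and given $v$, on each side separately. This shows that they form an operator $\Theta$ with
\[
\|\Theta\|_\pi\le N^2\sum_{p,p'\ge1}(Cw)^{p+p'}\le C\sqrt N .
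\]
Thus $\Omega\cJ=(O'\otimes O'')\,e^\Theta$ on this sector, with $\|e^{\pm\Theta}\|_\pi\le e^{C\sqrt N}$. Moreover, by lemma \ref{typ}(b),
\[
\|O'\|\,\|O''\|=\|\Omega\cJe^{-\Theta}\|\le e^{o(N)}.
\]
Summing over the patterns, the relevant restriction of $\Omega\cJ$ has $\|\cdot\|_\pi\le e^{o(N)}$.
\end{proof}

\section{Quasiparticle formula for the entropy\label{s6}}

It remains to pass from proposition \ref{transfer} to the entropy. Bounding the largest Schmidt coefficient and the effective Schmidt rank is a standard device in the theory of entanglement transformations, see for instance \cite{HW}. We need the following version.

\subsection{A criterion for the entanglement spectrum}

\begin{lemma}\label{criterion}
Let $F_N$ and $\Psi_N$ be bipartite unit vectors and let $\Sigma\ge0$. Assume that:
\begin{enumerate}
\item[1.] for every $\delta>0$, the Schmidt weights $p$ of $F_N$ with $|\frac1N\log p+\Sigma|>\delta$ have an exponentially small sum;
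\item[2.] for every $\beta>0$, there are operators $O_N$ with $\|O_N\|_\pi\le e^{\beta N}$ for large $N$ and $\|\Psi_N-O_NF_N\|\to0$.
\end{enumerate}
Then, for every $\delta>0$, the sum of the Schmidt weights $p$ of $\Psi_N$ with $|\frac1N\log p+\Sigma|>\delta$ tends to zero.
\end{lemma}

\begin{proof}
Write $F_N=F'+F''$, where $F''$ collects the exceptional Schmidt terms of assumption 1. Then
\[
\|F'\|_\infty\le e^{-N(\Sigma-\delta)/2},\qquad\|F'\|_1\le e^{N(\Sigma+\delta)/2}.
\]
Choose $\beta\le\delta$ so small that $e^{\beta N}\|F''\|\to0$. The Schmidt coefficients $\mathsf s_k$ of $O_NF'$ are at most $e^{-N(\Sigma-3\delta)/2}$, and their sum is at most $e^{N(\Sigma+3\delta)/2}$. So the squares of those below $e^{-N(\Sigma+4\delta)/2}$ add up to at most $e^{-\delta N/2}$.

Since $\|\Psi_N-O_NF'\|\to0$, Mirsky's inequality for ordered singular values gives $\sum_k(\sqrt{p_k}-\mathsf s_k)^2\to0$. If $\sqrt{p_k}$ is not between $\mathsf s_k/2$ and $2\mathsf s_k$, then $p_k\le4(\sqrt{p_k}-\mathsf s_k)^2$. These indices therefore carry a vanishing weight, and the claim follows with $5\delta$ in place of $\delta$.
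\end{proof}

\begin{lemma}\label{UI}
Let $p_k$ be the Schmidt weights of $\psi_t$, and choose the index $k$ with probability $p_k$. The random variables $-\frac1N\log p_k$ are uniformly integrable.
\end{lemma}

\begin{proof}
Let $H_A$ be the second quantized Neumann Laplacian on $NA$, so that $H\ge H_A\otimes1$ as forms. Let $E\ge1$. By lemma \ref{energy}, $\psi_t$ is within $CE^{-1/4}$ of a vector with spectral support in $H\le EN$. By Markov's inequality, it is then within $CE^{-1/4}$ of a vector with spectral support in $H_A\le E^2N$.

The one-particle Neumann levels $\lambda_i$ satisfy $\sum_ie^{-\lambda_i/E^2}\le CNE$. So the number of states of at most $N$ bosons with $H_A\le E^2N$ is at most
\[
e^N(2E)^N\prod_i\Big(1-\frac{e^{-\lambda_i/E^2}}{2E}\Big)^{-1}\le(C_0E)^N,
\]
with $C_0\ge1$. Hence $\sum_{k>(C_0E)^N}p_k\le CE^{-1/2}$. Among the remaining indices, those with $p_k<(C_0E)^{-2N}$ carry weight at most $(C_0E)^{-N}$. Thus $-\frac1N\log p_k$ exceeds $2\log(C_0E)$ with probability at most $CE^{-1/2}$, which is a uniform exponential tail.
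\end{proof}

\subsection{Entropy on the ballistic scale}

\begin{thm}\label{main}
Let $c>0$, $n>0$, $t\ge0$, and let $A$ be a finite union of bounded intervals. For the quench \eqref{quench}, as $N\to\infty$ through even values,
\begin{equation}\label{ABF}
\frac{S_N(A,t)}N\ \to\ \int_0^\infty dx\int_\RR du\ s_{n(x)}(u)\ \one\big[X_t(x,u)\in A,\ X_t(x,-u)\notin A\big].
\end{equation}
Moreover, if $k$ is chosen with probability $p_k$, then $-\frac1N\log p_k$ converges in probability to the same limit.
\end{thm}

\begin{proof}
Take $B$ as in \eqref{B}. Lemma \ref{gauss}(iii) and proposition \ref{transfer} are the two assumptions of lemma \ref{criterion}. So $-\frac1N\log p_k$ converges in probability to
\begin{equation}\label{Sigma}
\Sigma=\int_{B\setminus\check B}\sigma\big(\vartheta(y,u)\big)\,\frac{dy\,du}{2\pi}.
\end{equation}
By lemma \ref{UI} its mean, which is $S_N(A,t)/N$, has the same limit.

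In \eqref{Sigma} substitute $y=Y_0(x,u)$ with $x>0$. By lemma \ref{char}, the measure $\sigma(\vartheta)\,dy/2\pi$ becomes $s_{n(x)}(u)\,dx$. Since $Y_0$ is even in $u$, definition \eqref{X} shows that $(y,\pm u)\in B$ exactly when $X_t(x,\pm u)\in A$.
\end{proof}

Formula \eqref{ABF} is the prediction of \cite{ABF}: a pair contributes its Yang--Yang entropy when exactly one of its members lies in $A$.

\subsection{Reduction to the homogeneous quench}

We finally look at lengths and times that are small compared with the scale of the profile. Every positive density is of the form $n(x)$ for some $n$ and $x>0$.

\begin{coro}\label{homog}
For every $x>0$,
\[
\lim_{\lambda\downarrow0}\ \lim_{N\to\infty}\frac{S_N(x+\lambda A,\lambda t)}{\lambda N}
=\int_\RR s_{n(x)}(u)\ \Big|A\setminus\big(A+2t\,v^{\rm eff}_{n(x)}(u)\big)\Big|\,du,
\]
where $|\cdot|$ is Lebesgue measure. For a single interval of length $\ell$, the right-hand side is the Alba--Calabrese expression
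\[
\int_\RR s_{n(x)}(u)\,\min\big(\ell,\,2t|v^{\rm eff}_{n(x)}(u)|\big)\,du .
\]
\end{coro}

\begin{proof}
Apply \eqref{Sigma} to the set $x+\lambda A$ and the time $\lambda t$, and let $B_u$ be the section of $B$ at rapidity $u$. By \eqref{dY}, the endpoints of $\lambda^{-1}(B_u-Y_0(x,u))$ converge, uniformly in $u$, to those of $1^{\rm dr}(u)\,(A-tv^{\rm eff}_{n(x)}(u))$. The functions $Y_0$ and $1^{\rm dr}$ are even in $u$, and $v^{\rm eff}$ is odd. Therefore
\[
\frac1\lambda\int_{B_u\setminus B_{-u}}\sigma(\vartheta(y,u))\,\frac{dy}{2\pi}\ \to\ s_{n(x)}(u)\,\Big|A\setminus\big(A+2tv^{\rm eff}_{n(x)}(u)\big)\Big| .
\]
Dominated convergence applies, because $|B_u|\le C\lambda$ and $\sigma(\vartheta)\le C\sqrt{\vartheta_n(u)}\le C/(1+u^2)$.
\end{proof}

\section{Conclusion\label{s7}}

The quasiparticle picture holds for an interacting Bethe Ansatz Hamiltonian, at every repulsive coupling, with the Yang--Yang entropy and the dressed velocities. The proof also shows why the formula keeps its free fermion form. The factor $\Omega$ of the coproduct deflects the quasiparticles by macroscopic distances, but it has norm $\|\cdot\|_\pi$ of size only $e^{o(N)}$. Since unions of intervals are allowed, the result also gives the mutual information of disjoint intervals.

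The exponential profile was chosen because its overlap with the Bethe vectors is a single product. We expect \eqref{ABF} to hold for general slowly varying profiles, and \eqref{AC} to hold when the thermodynamic limit of a flat condensate is taken first. Both statements remain open.

R\'enyi entropies should be governed by atypical rapidity distributions \cite{BKALC}, and they would require a large deviation version of lemma \ref{odd}. It would also be interesting to treat nested models. Their coproduct formula has the same shape \cite{LPR}, but their spectrum contains strings.

\appendix
\section{Proof of lemma \ref{gauss}\label{app}}

We drop the index $h$. We identify $\mathfrak h$ with $L^2(\RR,dx)$ by the Fourier transform, so that $u=-i\partial_x$, and we put $y=x/N$.

\paragraph{Quasi-free states.}
With fermionic creation operators $a^*$, one has $\tilde G=\exp\big(\frac12\int K(x,x')a^*(x)a^*(x')\big)|0\rangle$, where
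\[
K=n\,b(u)\,K_0\,b(u),\qquad K_0(x,x')=\sgn(x'-x)\,\phi(x)\phi(x'),\qquad\phi(x)=e^{-\eta x}\one_{x>0}.
\]
The vector $F$ has the same form with kernel $K_F=VKV^T$. We use the following standard facts about such states, see \cite{Peschel,BR}. One has $\|\tilde G\|^2=\det(1+K^*K)^{1/2}$, and the one-body density matrix is $\varrho=KK^*(1+KK^*)^{-1}$. The generalized density matrix is the projection $\mathsf Q+\operatorname{diag}(0,1)$, with
\[
\mathsf Q=\begin{pmatrix}\varrho&K(1+K^*K)^{-1}\\ K^*(1+KK^*)^{-1}&-K^*K(1+K^*K)^{-1}\end{pmatrix}.
\]
The reduced state on a set of modes is unitarily equivalent to $\bigotimes_i\operatorname{diag}(1-\nu_i,\nu_i)$ with $\nu_i\le\frac12$. Here $\nu_i$ and $1-\nu_i$ are the eigenvalues of the compression of the generalized density matrix to these modes.

\paragraph{Tails.}
The substitution $x\mapsto e^{-2\eta x}$ turns $K_0$ into $\pm(2\eta)^{-1}$ times the operator with kernel $\sgn$ on $L^2(0,1)$. So the singular values of $K$ satisfy
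\begin{equation}\label{sv}
\mathsf s_k(K)\le CN/k .
\end{equation}
Since $\varrho\le1$ and $\varrho\le KK^*$, any contraction $Z$ satisfies
\[
\tr Z\varrho Z^*\le\sum_k\min\big(1,\mathsf s_k(ZK)^2\big).
\]
Taking $Z=1$ gives $\tr\varrho\le CN$. Now let $R\ge2$.

For $Z=\one_{|v|>R}V$, we use that the kernel of $K_0$ in rapidity space is $\frac1z\big(\frac1{z'}-\frac2{z+z'}\big)$. This gives $\|ZK\|_{\rm HS}^2\le CN/R$.

For $Z=\one_{|y|>R}V$, write $K=b\,\phi^{1/2}K'$. The operator $K'$ also obeys \eqref{sv}, by the same substitution with $\eta/2$. For $g\in\mathfrak h$,
\[
\sum_\xi(Ny)^2|\langle e_\xi,g\rangle|^2=\sum_v\|\partial_u(\chi_vg)\|^2\le2\|\partial_ug\|^2+Cw^{-2}\|g\|^2 .
\]
Since $\|x\phi^{1/2}\|_\infty\le CN$, it follows that $\|Zb\,\phi^{1/2}\|\le C/R$. So $\mathsf s_k(ZK)\le CN/(Rk)$.

In both cases $\tr Z\varrho Z^*\le CN/R$. With $\varrho_\xi=\langle e_\xi,\varrho e_\xi\rangle$, we obtain the first of the bounds
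\begin{equation}\label{tails}
\sum_\xi\varrho_\xi\,(2+|\xi|)^{1/2}\le CN,\qquad\sum_\xi\varrho_\xi^{9/10}\le CN .
\end{equation}
The second follows from the first by H\"older's inequality.

\paragraph{Symbols.}
Let $\Op$ be the Weyl quantization in $(y,u)$, with Planck constant $1/N$. It satisfies $\|\Op(a)\|_{\rm HS}^2=\frac N{2\pi}\|a\|_2^2$. For $a\in L^2\cap L^\infty$ and uniformly bounded operators $Z_N$, write $Z_N\sim a$ if $\|Z_N-\Op(a)\|_{\rm HS}^2=o(N)$. The symbol calculus for Schwartz functions \cite{Zworski} and density in $L^2$ give the following rules. If $Z\sim a$ and $Z'\sim a'$, then
\[
Z^*\sim\bar a,\qquad ZZ'\sim aa',\qquad\frac{2\pi}N\tr ZZ'\to\int aa' .
\]
Multiplication by a bounded function of $y$ alone, or of $u$ alone, multiplies the symbol by this function.

The operator $T_g=V^*gV$ also multiplies symbols by $g$, for any bounded $g$ that is continuous almost everywhere. Indeed, for $g\in C_c^\infty$, Poisson summation in $y$ and Schur's test give $\|T_g-\Op(g)\|=O(w+1/(Nw))$. Consequently the measures $\frac{2\pi}N\sum_\xi\|\Op(a)^*e_\xi\|^2\delta_\xi$, which have mass $\|a\|_2^2$, converge weakly to $|a|^2dy\,du$. The general case follows by approximating $g$ in $L^2(|a|^2dy\,du)$ and using
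\[
\|T_g\Op(a)\|_{\rm HS}^2\le\sum_\xi|g(\xi)|^2\,\|\Op(a)^*e_\xi\|^2 .
\]

We claim that
\begin{equation}\label{symbol}
\mathsf Q\sim\mathsf q=\frac1{1+|k|^2}\begin{pmatrix}|k|^2&k\\ \bar k&-|k|^2\end{pmatrix},\qquad
k(y,u)=\frac{2in}u\,b(u)^2e^{-ny}\one_{y>0}.
\end{equation}
Note that $|k|^2/(1+|k|^2)=\vartheta^h$.

To prove \eqref{symbol}, let $K_\delta$ be obtained from $K$ by inserting $e^{-\delta|x-x'|}$ in $K_0$. It is bounded uniformly in $N$, and $K_\delta\sim k\,u^2/(u^2+\delta^2)$. By polynomial approximation, \eqref{symbol} holds for $K_\delta$ with this symbol in place of $k$. As $\delta\to0$, the corresponding matrix symbols tend to $\mathsf q$ in $L^2$.

The difference $K-K_\delta$ comes from the kernel
\[
\phi(x)\,\omega_\delta(x'-x)\,\phi(x'),\qquad\omega_\delta(x)=\sgn(x)(1-e^{-\delta|x|}),\qquad\|\omega_\delta'\|_2^2=\delta .
\]
Divide $\RR_+$ into intervals on which $\int\phi^{1/2}=\delta^{-1/3}$, except possibly the last one, on which it is smaller. In $\omega_\delta(x'-x)$, replace $x$ by the left end $x_*$ of its interval. The new kernel has rank at most $C\delta^{1/3}N+1$. Since $(x-x_*)\phi(x)^{1/2}\le\delta^{-1/3}$, the squared Hilbert--Schmidt norm of the error is at most
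\[
\delta\int\phi^2(x-x_*)^2dx\le C\delta^{1/3}N .
\]
The entries of $\mathsf Q$, apart from constants, are linear combinations of blocks of the resolvents at $\pm i$ of $\big(\begin{smallmatrix}0&K\\K^*&0\end{smallmatrix}\big)$. So replacing $K$ by $K_\delta$ changes $\mathsf Q$ by an operator whose squared Hilbert--Schmidt norm is at most $C\delta^{1/3}N+C$. This proves \eqref{symbol}.

\paragraph{Proof of (i).}
The operator $\varrho$ is the upper left block of both $\mathsf Q$ and $\mathsf Q^2$. So $\frac{2\pi}N\tr\varrho^j\to\int(\vartheta^h)^j$ for all $j\ge1$. Polynomial approximation gives, for every $R$,
\[
\frac{2\pi}N\sum_i\min\big(R,\log(1+\mathsf s_i(K)^2)\big)\to\int\min\big(R,\log(1+|k|^2)\big)\,dy\,du .
\]
By \eqref{sv}, the error made by the truncation tends to zero as $R\to\infty$, uniformly in $N$. This proves (i).

\paragraph{Proof of (ii).}
For bounded $g$, the mean of $\frac1N\sum_jg(\xi_j)$ is $\frac1N\tr T_g\varrho$, which tends to $\int g\,\vartheta^h\frac{dy\,du}{2\pi}$. By \eqref{tails}, this extends to $|g|\le W$.

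Let $g$ be bounded again, and write $g(I)=\sum_{\xi\in I}g(\xi)$. By the Cauchy--Binet formula,
\[
\langle F,e^{\sum_jg(\xi_j)}F\rangle^2\,\det(1+K_F^*K_F)=\sum_{|I|=|I'|}|\det(K_F)_{I,I'}|^2\,e^{g(I)+g(I')} .
\]
The minors $|\det(K_F)_{I,I'}|$ are symmetric in $I$ and $I'$, and $2e^{g(I)+g(I')}\le e^{2g(I)}+e^{2g(I')}$. So the right-hand side is at most $\det(1+K_F^*e^{2g}K_F)$. Concavity of $\log\det$ now yields
\[
\log\langle F,e^{\sum_jg(\xi_j)}F\rangle\le\frac12\sum_\xi\varrho_\xi\big(e^{2g(\xi)}-1\big).
\]
By truncation and \eqref{tails}, for $|g|\le W$ and $|\theta|\le\frac18$,
\[
\log\langle F,e^{\theta\sum_jg(\xi_j)}F\rangle\le\theta\sum_\xi\varrho_\xi\,g(\xi)+C\theta^2N .
\]
Chernoff's bound proves (ii).

\paragraph{Proof of (iii).}
Let $\mathsf P$ be the generalized density matrix of $F$, and let $\mathsf B=\one_B\oplus\one_B$. The operator $\mathsf D=\mathsf B\mathsf P(1-\mathsf B)\mathsf P\mathsf B$ has the eigenvalues $\nu_i(1-\nu_i)$, each twice. Its two diagonal entries at $\xi$ are at most $\varrho_\xi$. So concavity and \eqref{tails} give
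\begin{equation}\label{nu}
\sum_i\nu_i^{9/10}\le CN .
\end{equation}

Complex conjugation in position space sends $e_{(y,v)}$ to $e_{(y,-v)}$. Hence
\[
\tr\mathsf D^j=\tr\big(\mathsf S\,\mathsf Q\,(1-\mathsf S)\,\mathsf Q\big)^j,\qquad\mathsf S=T_{\one_B}\oplus T_{\one_{\check B}} .
\]
The symbol of the operator under the trace vanishes where $\one_B=\one_{\check B}$. Elsewhere its trace is $\big(\vartheta^h(1-\vartheta^h)\big)^j$. Since $\vartheta^h$ is even in $u$, we get
\[
\frac1N\sum_i\big(\nu_i(1-\nu_i)\big)^j\to\int_{B\setminus\check B}\big(\vartheta^h(1-\vartheta^h)\big)^j\,\frac{dy\,du}{2\pi}\qquad(j\ge1).
\]
The entropy $\sigma(\nu)$ is a continuous function of $\nu(1-\nu)$, and \eqref{nu} controls the small $\nu_i$. Therefore $\frac1N\sum_i\sigma(\nu_i)\to\Sigma$.

Finally, choose a Schmidt weight $p$ of $F$ with probability $p$. Then $-\log p$ is a sum of independent variables $\zeta_i$, equal to $-\log\nu_i$ with probability $\nu_i$ and to $-\log(1-\nu_i)$ otherwise. For $|\theta|\le\frac1{20}$, the logarithm of the mean of $e^{\theta\zeta_i}$ is at most $\theta\sigma(\nu_i)+C\theta^2\nu_i^{9/10}$. Chernoff's bound and \eqref{nu} prove (iii). \qed

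\end{document}
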